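# A mass gap for three-dimensional compact lattice QED at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three-dimensional U(1) lattice gauge theory with the Wilson action has a mass gap at every coupling, and that its free energy is smooth. The result follows from exponential decay of sign clusters, at all temperatures, for a class of integer-valued height functions on $\mathbb Z^3$. The proof uses block averaging and a split into large and small fields, as in the work of Balaban and Dimock, with correlation inequalities in place of cluster expansions.

## 1. Introduction

### Results

Let $\Delta\subset\mathbb Z^3$ be a rectangular box. Put an angle $\theta_e$ on each edge, and let $\theta_p$ be the oriented sum around the plaquette $p$. The Wilson theory with free boundary conditions is the probability measure
$$Z_{\Delta,\beta}^{-1}\prod_p e^{\beta\cos\theta_p}\prod_e d\theta_e .$$
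For a finitely supported integer function $s$ on plaquettes, put $W_s=\exp(i\sum_p s_p\theta_p)$. These observables are the Wilson loops and their products.

**Theorem 1.** For every $\beta>0$ there is $m>0$ such that, for every box and all $s,s'$ supported in it,
$$|\langle W_sW_{s'}\rangle-\langle W_s\rangle\langle W_{s'}\rangle|\le Ce^{-m\,\mathrm{dist}(\mathrm{supp}\,s,\ \mathrm{supp}\,s')}.$$
The constant $C$ depends only on $\beta$ and $\|s\|_1+\|s'\|_1$. Both constants can be chosen uniformly for $\beta$ in compact subsets of $(0,\infty)$.

**Corollary 2.**

(a) In the infinite-volume limit, the transfer operator on the gauge-invariant Hilbert space has spectrum in $\{1\}\cup[0,e^{-m}]$, and the eigenvalue $1$ is simple.

(b) The free energy is $C^\infty$ on $(0,\infty)$.

Call an even probability weight $w=e^{-V}>0$ on $\mathbb Z$ *admissible* if:

- **(W1)** $V''(j):=V(j+1)-2V(j)+V(j-1)$ is nonnegative and nonincreasing for $j\ge0$;
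- **(W2)** $\hat w(\theta):=\sum_jw(j)e^{ij\theta}>0$ for all $\theta$.

By (W1), $w$ is nonincreasing in $|j|$, has exponential tails, and satisfies $w(j)\ge ce^{-Cj^2}$.

For finite $\Lambda\subset\mathbb Z^3$, let $\mu_\Lambda$ be the law on functions $h:\mathbb Z^3\to\mathbb Z$ vanishing off $\Lambda$ with weight $\prod_{xy}w(h_x-h_y)$, the product being over edges that meet $\Lambda$. Given $h$, declare each edge $xy$ *closed* independently with probability
$$w(|h_x|+|h_y|)/w(h_x-h_y),$$
and *open* otherwise. The open components are the *sign clusters*.

**Theorem 3.** For every admissible $w$ there are $c,C>0$ such that, for all $\Lambda,x,y,n$,
$$\mu_\Lambda(\text{the sign cluster of $x$ reaches distance }n)\le Ce^{-cn},\qquad 0\le\mu_\Lambda[h_xh_y]\le Ce^{-c|x-y|}.$$

This covers the discrete Gaussian and solid-on-solid models at every temperature. By Lemma 17 it also covers the dual of the Wilson action.

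### Previous work

Polyakov [19] predicted that monopoles produce both confinement and a mass gap in this theory. For the Wilson action, Osterwalder and Seiler [18] proved both at small $\beta$. Glimm and Jaffe [7] proved logarithmic confinement at all $\beta$; see also [2].

Göpfert and Mack [8] made Polyakov's mechanism rigorous for the Villain action, whose dual is the discrete Gaussian model. Exponential decay for that model at all temperatures is commonly attributed to them [12, §7], and I claim no novelty in that case. Their expansions use the Gaussian form of the dual weight.

The strongest result I know for the Wilson action is Tomar's recent area law at every coupling [22]. That theorem bounds loop expectations, which are monotone in $\beta$. It does not address truncated correlations. As noted in [22, §1.2], a mass gap for all $\beta$ is sometimes quoted as known, but the expansions of [8] do not apply to the Wilson action as they stand. To my knowledge, Theorem 1 was previously known only at strong coupling.

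In two dimensions, Lammers [13] proved by planar methods that localized height functions satisfying (W1) have exponential decay. He left open whether the Bessel weight satisfies (W1) for all $\beta$. Lemma 17 shows that it does.

The proof below gives no useful lower bound on $m$ as $\beta\to\infty$, and it treats only free boundary conditions for the gauge field.

### Method

The organizing idea comes from Dimock's treatment [3] of the ultraviolet problem in QED$_3$, which follows Balaban [1]. One writes the field as a block average plus a fluctuation. The gradient action controls the fluctuation, regions with a large field are exponentially rare, and elsewhere the block average is a weak background. We apply this idea to an infrared problem, in four steps.

1. A block-spin recursion shows that block averages concentrate near the integers (§3).
2. A large-field estimate gives a Gaussian bound for external fields supported on thin sets (§4).
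3. This bound survives a perturbation that enlarges the sign clusters. The action absorbs the fluctuation part of the perturbation, and the remainder is split into small and large fields (§5).
4. This stability makes clusters of large volume unlikely (§6). Long clusters of small volume are easy to cut (§7).

We use without proof the FKG, Holley and Griffiths (GKS) inequalities, monotonicity of the FK–Ising model [9], the Peierls contour count, and the isoperimetric inequality in a cube.

**Notation.** Constants $c,C$ depend only on $w$ unless stated otherwise. Distances are in the sup norm. A cube of side $r$ has $r^3$ sites. For $r$ a power of $2$, an *$r$-block* is a cube $rz+\{0,\dots,r-1\}^3$ with $z\in\mathbb Z^3$. All unions of blocks are finite.

We write $Y_b$ for the average of $h$ over the block $b$. We also write $\mathbf n=\nabla h$, $h(f)=\sum_xf_xh_x$, and $\|y\|=\mathrm{dist}(y,\mathbb Z)$ for real $y$.

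## 2. Correlation inequalities

### 2.1 Comparison of gradient models

We use Ginibre's duplication method [6]; compare [5, 15, 21]. Fix a finite set $\mathcal E$ of oriented edges. For real functions $p,p'$ on $\mathbb Z^{\mathcal E}$, write $p\succcurlyeq p'$ if the kernel
$$(u,v)\mapsto 1_{u\equiv v\ (\mathrm{mod}\ 2)}\;p\Big(\frac{u-v}2\Big)\,p'\Big(\frac{u+v}2\Big)$$
is positive semidefinite. By Schur's product theorem, such relations can be multiplied. We need three families of examples.

- For subgroups $\mathcal L\subset\mathcal L'$, we have $1_{\mathcal L}\succcurlyeq1_{\mathcal L'}$. The kernel is $1_{u\in\mathcal L'}1_{u-v\in2\mathcal L}$.
- For $q(j)=e^{-\alpha|j|}$, we have $q\succcurlyeq q$. On each parity class the kernel is $e^{-\alpha\max(|u|,|v|)}$, a positive mixture of the kernels $1_{|u|\le t}1_{|v|\le t}$.
- For real linear $X$ and $z\ge0$, we have $\cos X\succcurlyeq1$, $1\succcurlyeq e^X$, and $e^{z\cos X}\succcurlyeq e^{z\cos(X-\phi)}$. The last follows from $\cos(a-b)+\cos(a+b-\phi)=2\cos(a-\phi/2)\cos(b-\phi/2)$.

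**Lemma 4.** Let $p\succcurlyeq p'$ be even probability weights, and let $A\succcurlyeq A'$ be integrable for both. Then
$$\mathbb E_p[A']\,\mathbb E_{p'}[A]\le\mathbb E_p[A]\,\mathbb E_{p'}[A'].$$

*Proof.* Let $\mathsf K$ and $\mathsf N$ be the kernels of the two pairs. The right side minus the left side is $\sum\mathsf K(u,v)[\mathsf N(u,v)-\mathsf N(u,-v)]$. Since $\mathsf K(-u,-v)=\mathsf K(u,v)$, this equals
$$\tfrac12\sum\mathsf K(u,v)\big[\mathsf N(u,v)-\mathsf N(u,-v)-\mathsf N(-u,v)+\mathsf N(-u,-v)\big].$$
The bracket is a positive semidefinite kernel, so the sum is nonnegative. ∎

In particular $\mathbb E_pe^X\le\mathbb E_{p'}e^X$. Here integrability under $p$ need not be assumed: restrict $u,v$ to a large symmetric box and use monotone convergence.

If a law satisfies $P\succcurlyeq\prod_eq(\mathbf n_e)$, then comparison with independent variables gives
$$\mathbb Ee^{\mathbf n\cdot\xi}\le e^{C\|\xi\|_2^2}\ \ (\|\xi\|_\infty\le c),\qquad\mathbb E[1-\cos(\mathbf n\cdot\xi)]\le C\|\xi\|_2^2,\qquad P(\mathbf n|_\Gamma=0)\ge e^{-C|\Gamma|}.\tag{1}$$

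The next lemma says that the action can absorb a small perturbation of either sign.

**Lemma 5.** For admissible $w$ there are $\alpha,C_1>0$ with the following property, where $q(j)=e^{-\alpha|j|}$. Let $g(\mathbf n)=\int\cos(\mathbf n\cdot\xi)\,\rho(d\xi)$ for a real signed measure $\rho$ with $\int e^{C_1\|\xi\|_1}|\rho|(d\xi)\le\frac12$. Then
$$e^{g}\prod_ew(\mathbf n_e)\succcurlyeq\prod_eq(\mathbf n_e).$$

*Proof.* Let $\sigma=\min\hat w$. Choose $\alpha$ so that $\sum w(j)(e^{\alpha|j|}-1)\le\sigma/2$ and $\sum|j|w(j)e^{\alpha|j|}<\infty$. For one edge and $u-v=2j$, put
$$\mathsf K_\theta(u,v)=e^{i\theta j}w(j)R(u,v),\qquad R(u,v)=e^{\alpha(|u|+|v|-|u+v|)/2}\in[1,e^{\alpha|j|}].$$
This is the kernel of the pair $(e^{i\theta\,\cdot}w,q)$, multiplied on both sides by a positive diagonal matrix.

With $R$ replaced by $1$, the operator $\mathsf K_0$ on $\ell^2(\mathbb Z)$ would be at least $\sigma$. Schur's test therefore gives $\mathsf K_0\ge\sigma/2$ and $\|\mathsf K_\theta-\mathsf K_0\|\le C|\theta|$. Also $\mathsf K_\theta$ is unitarily conjugate to $\mathsf K_0$. Hence $0\le\mathsf K_\theta\le e^{C_1|\theta|}\mathsf K_0$. Taking tensor products over edges gives
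$$0\le\mathsf K_\xi\le e^{C_1\|\xi\|_1}\mathsf K_0 .$$

Expanding the exponential, $e^g=1+\int e^{i\mathbf n\cdot\xi}\rho'(d\xi)$ with $\rho'$ real and $\int e^{C_1\|\xi\|_1}|\rho'|(d\xi)\le e^{1/2}-1<1$. So $\mathsf K_0+\int\mathsf K_\xi\,\rho'(d\xi)\ge0$. ∎

Fix this $q$ from now on. It is itself admissible, since its Fourier transform is a Poisson kernel. Let $\mu^*_\Lambda$ be the height model with weight $q$, and put
$$F^*(f)=\sup_\Lambda\log\mu_\Lambda^*[e^{h(f)}].$$
Gradients of functions supported in $\Lambda$ form a subgroup. Lemmas 4 and 5 therefore give
$$\log\mu_\Lambda[e^{h(f)}]\le F^*(f).\tag{2}$$

### 2.2 Sign clusters

In this subsection $\mu$ is a *tilted measure*, proportional to $\exp(\sum_xt_x1_{h_x\ne0})\,\mu_\Lambda$. Edges are opened as before, and $\omega_e$ is the indicator that $e$ is open.

Put $a=|h|$. In the joint law of $(h,\omega)$, a closed edge has weight $w(a_x+a_y)$. An open edge has weight $1_{h_xh_y>0}[w(a_x-a_y)-w(a_x+a_y)]$. Given $(a,\omega)$, the clusters therefore carry independent uniform signs, and
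$$\mu[e^{h(f)}]=\mu\Big[\prod_{\text{clusters }K}\cosh\sum_{x\in K}f_x|h_x|\Big].\tag{3}$$
In particular, replacing $f$ by any $f'\ge|f|$ can only increase this quantity. The same holds for $F^*$.

Let $Z$ be the family of variables $Z_x=|h_x|$ and $Z_e=\omega_e$, for sites and edges in $\Lambda$. Call a set $I$ of sites and edges *complete* if it contains the endpoints of each of its edges. The following is a form of the absolute-value FKG property of Lammers and Ott [14].

**Lemma 6.** For complete $I$, the conditional law of $Z$ given $Z_I$ is stochastically increasing in $Z_I$.

*Proof.* For $a,b\ge0$ and signs $\sigma,\sigma'$, write $w(\sigma a-\sigma'b)=e^{A(a,b)+J(a,b)\sigma\sigma'}$, where
$$J=\tfrac12[V(a+b)-V(a-b)],\qquad A=-\tfrac12[V(a+b)+V(a-b)].$$
The mixed differences of $J$ and $A$ are $\frac12[V''(a-b)\pm V''(a+b+1)]$, which are nonnegative by (W1). So both functions are supermodular. Since $J$ vanishes on the axes, it is also nonnegative and increasing.

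Given $Z_I$, the law of $a$ is proportional to a product of single-site factors times
$$\prod_{e\notin I}e^{A_e(a)}\;\mathcal Z(J(a),\omega_I).$$
Here $\mathcal Z$ is the Ising partition function with couplings $J_e(a)$ for $e\notin I$, and with signs tied along the open edges of $I$.

By GKS, the derivatives $\partial\log\mathcal Z/\partial J_e$ are nonnegative and increase with $J$ and $\omega_I$. Moreover $J(a\vee a')-J(a')\ge J(a)-J(a\wedge a')\ge0$. For $\omega_I\le\omega_I'$ it follows that
$$\frac{\mathcal Z(J(a\vee a'),\omega'_I)}{\mathcal Z(J(a'),\omega'_I)}\ge\frac{\mathcal Z(J(a),\omega_I)}{\mathcal Z(J(a\wedge a'),\omega_I)}.$$
Together with the supermodularity of $A$, this is Holley's criterion for the law of $a$.

Given $a$, the remaining edges form an FK–Ising model with couplings $J(a)$ and wiring $\omega_I$. That model is increasing in both. ∎

By sampling the sites and then the edges one at a time, we can write $Z$ as an increasing function of independent uniform variables. So $Z$ is positively associated. Consequently its law increases with $\Lambda$ and with each $t_x$.

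We next need a version of the OSSS inequality [17]. The proof adapts that of Duminil-Copin, Raoufi and Tassion [4]. Explorations that query sites before edges appear in [10, 23].

**Lemma 7.** Let $g(Z)\in\{0,1\}$ be determined by an adaptive exploration that queries an edge only after its endpoints. Let $\pi_x$ be the probability that the site $x$ is queried. For every increasing event $A$,
$$\mathrm{Cov}(1_A,g)\le7\sum_x\pi_x\big(\mu(A)-\mu(A\mid h_x=0)\big).$$

*Proof.* Continue the exploration past its stopping time $T$, under the same ordering rule, until all variables are queried. Let $u_s,u'_s$ be independent uniform variables. Generate $Z$ by giving the $s$-th queried variable $i_s$ the $u_s$-quantile of its conditional law. Then $i_s$ and the event $\{s\le T\}$ are functions of $u_1,\dots,u_{s-1}$.

Generate $Z^t$ along the same order $i_1,i_2,\dots$, using $u_s$ when $t<s\le T$ and $u'_s$ otherwise. Every step uses a fresh uniform variable. So $Z^0$ has law $\mu$, and $g(Z^0)=g(Z)$. Also $Z^T$ has law $\mu$ and is independent of $Z$. Hence
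$$\mathrm{Cov}(1_A,g)=\mathbb E\sum_{t\le T}g(Z)\big(1_A(Z^{t-1})-1_A(Z^t)\big).$$

Generate $\tilde Z^t$ like $Z^t$, but set the variable $i_t$ to $0$. This value always has positive conditional probability. By Lemma 6, $\tilde Z^t$ lies below both $Z^{t-1}$ and $Z^t$. So the $t$-th summand is at most $1_A(Z^{t-1})-1_A(\tilde Z^t)$.

Condition on $u_1,\dots,u_{t-1}$. Then $Z^{t-1}$ has law $\mu$. Let $x$ be $i_t$ if that is a site, and an endpoint of $i_t$ otherwise. The first $t-1$ variables of $\tilde Z^t$ have their $\mu$-law, which dominates their law under $\mu(\cdot\mid h_x=0)$. Under both laws the variable $i_t$ vanishes, and the remaining variables have their $\mu$-conditional law given the first $t$. By Lemma 6, $\tilde Z^t$ dominates $\mu(\cdot\mid h_x=0)$.

The $t$-th summand thus has conditional mean at most $\mu(A)-\mu(A\mid h_x=0)$. Each queried site accounts for itself and at most six edges. ∎

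**Lemma 8.** Let $G(h)$ be bounded, and suppose that changing any $h_x$ by one changes $G$ by at most $f_x$. Then
$$\log\mu[e^{G}]-\mu[G]\le3\log\mu[e^{2h(f)}].$$

*Proof.* Assume the right side is finite, and put $H=h(f)$. Write $\mu^X$ for the normalized measure $e^X\mu$. Since $V$ is convex, $\mu$ and $\mu^{\pm H}$ satisfy FKG in the variables $h$. The functions $H\pm G$ are increasing, so both $\mu$ and $\mu^G$ lie stochastically between $\mu^{-H}$ and $\mu^H$.

Let $D=\mu^H[H]=-\mu^{-H}[H]$, and note that $\mu[H]=0$. Then
$$\mu^G[G]-\mu[G]=(\mu^G-\mu)[G+H]-\mu^G[H]\le(\mu^H-\mu)[G+H]+D\le3D.$$
By convexity, $\log\mu[e^G]\le\mu^G[G]$ and $D\le\log\mu[e^{2H}]$. ∎

## 3. The block-spin recursion

Let $b$ be an $\ell$-block. We use three ways of writing differences of averages as $\mathbf n\cdot\xi$.

- **(F1)** For $x\in b$, $h_x-Y_b=\mathbf n\cdot\xi$ with $\xi$ supported in $b$ and $\|\xi\|_1\le3\ell$.
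- **(F2)** For an adjacent $\ell$-block $b'$, $Y_{b'}-Y_b=\mathbf n\cdot\xi$ with $\xi$ supported in $b\cup b'$ and $\|\xi\|_\infty\le\ell^{-2}$.
- **(F3)** For a block $B\supset b$, $Y_b-Y_B=\mathbf n\cdot\xi$ with $\xi$ supported in $B$, $\|\xi\|_\infty\le C\ell^{-2}$ and $\|\xi\|_2^2\le C/\ell$.

The first two follow by averaging over shortest paths. The third follows from the second by telescoping over dyadic scales.

Let $\nu_b$ be the model with weight $q$ on $b$ with free boundary conditions, with heights taken modulo a common integer shift. Then $Y_b$ is well defined modulo $1$. Put
$$\delta_\ell=\nu_b[1-\cos2\pi Y_b].$$

**Lemma 9.** Let $P$ be $\mu_\Lambda^*$ or $\nu_B$. Let $\mathcal B$ be a finite family of $\ell$-blocks with $\ell\ge2$, contained in $B$ in the second case. For $z\ge0$, $\eta>0$ and real $\phi_b$,
$$\mathbb E\prod_{b\in\mathcal B}e^{z\cos2\pi(Y_b-\phi_b)}\le\prod_{b\in\mathcal B}e^{z\delta_\ell}\,\nu_b\big[e^{z\cos2\pi(Y_b-\phi_b)}\big],\tag{4}$$
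$$P(\|Y_b\|\ge\eta\text{ for all }b\in\mathcal B)\le(C\delta_\ell/\eta^2)^{|\mathcal B|}.\tag{5}$$

*Proof.* Require $\mathbf n$ to be a gradient only inside each block of $\mathcal B$. This enlarges the subgroup and makes the blocks independent, with laws $\nu_b$. By (F1), $Y_b$ agrees modulo $1$ with a linear function of $\mathbf n$.

Apply Lemma 4, with $A'$ the product on the left of (4) and $A$ the same product with all $\phi_b=0$. We have $A\le e^{z|\mathcal B|}$, and $\nu_b[e^{z\cos2\pi Y_b}]\ge e^{z(1-\delta_\ell)}$ by Jensen's inequality. This proves (4).

Take $z=1/\delta_\ell$. Let $\zeta_b\in\mathbb R/\mathbb Z$ be independent with density proportional to $e^{z\cos2\pi\zeta}$, so that $\mathbb E\|\zeta_b\|^2\le C\delta_\ell$. By (4), the joint density of the block spins $Y_b+\zeta_b$ is at most $e^{|\mathcal B|}$ times the product of their densities under $\nu_b$.

Under $\nu_b$, the event $\|Y_b+\zeta_b\|\ge\eta/2$ has probability at most $C\delta_\ell/\eta^2$. Unless (5) is trivial, each event $\|\zeta_b\|\le\eta/2$ has probability at least $1/2$. This proves (5). ∎

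**Proposition 10.** $\delta_\ell\le C\ell^{-3}$.

*Proof. Step 1: $\delta_\ell\to0$.* Fix a power of two $r$. Divide an $\ell$-block $B$ into $N=(\ell/r)^3$ blocks $b$ of side $r$, and put $S=\sum_b\cos2\pi Y_b$.

Apply Lemma 5 to the weight $q$ in each block $b$, using (F1). This gives a weight $q'$, independent of $r$, and a number $z=z(r)>0$ such that the measure $\tilde\nu\propto e^{-zS}\nu_B$ satisfies $\tilde\nu\succcurlyeq\prod q'$.

Let $\mathcal D$ be the event that $h$ is constant on the outer layer of $B$. It is a subgroup, so also $\tilde\nu(\cdot\mid\mathcal D)\succcurlyeq\prod q'$. By (1), $\tilde\nu(\mathcal D)\ge e^{-C\ell^2}$.

On $\mathcal D$, normalize $h$ to vanish on the outer layer and outside $B$. Apply (F3) with larger and larger blocks, whose averages tend to zero. Then (1) gives $\tilde\nu[S\mid\mathcal D]\ge N(1-C/r)$. Two applications of Jensen's inequality yield
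$$z\,\nu_B[S]\ge-\log\nu_B[e^{-zS}]=\log\tilde\nu[e^{zS}]\ge zN(1-C/r)-C\ell^2.$$

By (1) and (F3), $\nu_B[1-\cos2\pi(Y_B-Y_b)]\le C/r$. Use $1-\cos(x+y)\le2(1-\cos x)+2(1-\cos y)$ and average over $b$. This gives
$$\delta_\ell\le C/r+Cr^3/(z\ell).$$
Let $\ell\to\infty$ and then $r\to\infty$.

*Step 2: the recursion.* Let $B$ have side $2\ell$, with eight sub-blocks $b$ of side $\ell$. Then $8Y_B=\sum Y_b$. Decoupling the sub-blocks by Lemma 4 gives
$$\nu_B[\cos16\pi Y_B]\ge(1-\delta_\ell)^8\ge1-8\delta_\ell .$$

On the small-field event $\|Y_B\|\le\eta\le1/100$ we have
$$1-\cos2\pi Y_B\le\frac{1+C\eta^2}{64}\,(1-\cos16\pi Y_B).$$
Outside this event, either all eight $\|Y_b\|$ are at least $\eta/2$, or some $|Y_b-Y_B|$ is. The first case is bounded by (5). The second has probability at most $Ce^{-c\eta^2\ell}$, by (1), (F3) and Chernoff's bound. Hence
$$\delta_{2\ell}\le\tfrac18(1+C\eta^2)\delta_\ell+(C\delta_\ell/\eta^2)^8+Ce^{-c\eta^2\ell}.$$

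Put $x_\ell=\delta_\ell+\ell^{-3}$ and $\eta=x_\ell^{1/12}$, so that $\eta^2\ell\ge x_\ell^{-1/6}$. For large $\ell$ we obtain
$$x_{2\ell}\le\tfrac18x_\ell\,(1+Cx_\ell^{1/6}).$$
Since $x_\ell\to0$, it decays geometrically along dyadic scales. The product of the factors $1+Cx_\ell^{1/6}$ therefore converges, and $x_\ell\le C\ell^{-3}$. ∎

## 4. A Gaussian bound on thin sets

An external field on a thick set can lift that set to another integer height. We exclude this by controlling the *thickness*
$$\mathrm{th}(U)=\max_b\frac{|U\cap b|}{\mathrm{side}(b)^2},$$
where $b$ runs over blocks of all sizes. For every finite $A$, with edge boundary $\partial A$,
$$|U\cap A|\le C\,\mathrm{th}(U)\,|\partial A|.\tag{6}$$
This is a discrete form of Gustin's boxing inequality. To prove it, cover $A$ by the maximal blocks in which its density exceeds $1/16$. They are disjoint, and by maximality $A$ has density at most $1/2$ in each. So each such block $b$ contains at least $c\,\mathrm{side}(b)^2$ edges of $\partial A$, and (6) follows by summing.

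**Lemma 11.** There are $\ell_0$ and $c_1>0$ such that $F^*(\lambda1_U)\le\lambda|U|/8$ whenever $U$ is a union of $\ell_0$-blocks and $0\le\lambda\,\mathrm{th}(U)\le c_1$.

*Proof.* Work under $\mu^*_\Lambda$, on the lattice of $\ell_0$-blocks. Let $\kappa_b$ be a nearest integer to $Y_b$. Let $N$ be the number of blocks in $U$, and put $s=\lambda\ell_0^3$. We fix a small $p>0$, then a large $\ell_0$, and then a small $c_1$. In particular $2s\le1$. We bound the two terms in $Y_b\le\|Y_b\|+\kappa_b$ separately.

*Fractional parts.* We have $e^{\|y\|}\le e^p(1+1_{\|y\|\ge p})$. So (5) gives $\mathbb E\exp\sum_{b\subset U}\|Y_b\|\le e^{2pN}$. By Jensen's inequality,
$$\log\mathbb E\exp\Big(2s\sum_{b\subset U}\|Y_b\|\Big)\le4psN.$$

*A Peierls bound.* For any finite set $\Gamma$ of bonds of the block lattice and integers $j_e\ge1$,
$$P(|\nabla_e\kappa|\ge j_e\text{ for all }e\in\Gamma)\le p^{\sum j_e}.\tag{7}$$
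Indeed, for each such bond either $|\nabla_eY|\ge j_e/2$, or $j_e=1$ and one of its blocks has $\|Y_b\|\ge1/4$. Split $\Gamma=\Gamma_1\cup\Gamma_2$ accordingly and fix the signs of $\nabla_eY$ on $\Gamma_1$. There are $3^{|\Gamma|}$ choices.

By (1), (F2) and Chernoff's bound with parameter $\sqrt{\ell_0}$, the event on $\Gamma_1$ has probability at most $\exp(C|\Gamma_1|-\frac12\sqrt{\ell_0}\sum_{\Gamma_1}j_e)$. By (5), the event on $\Gamma_2$ has probability at most $2^{|\Gamma_2|}(C\delta_{\ell_0})^{|\Gamma_2|/6}$. Cauchy–Schwarz now gives (7) for large $\ell_0$.

*Integer parts.* For each $j\ge1$, take the components of $\{\kappa\ge j\}$ and fill their holes. This produces finite connected sets $A$ with connected complement, with multiplicities $m_A$. A bond $e$ lies in at most $|\nabla_e\kappa|$ of their boundaries, counted with multiplicity.

Let $N_A$ be the number of blocks of $U$ in $A$. Then $\sum_{b\subset U}\kappa_b\le\sum_Am_AN_A$. By (6) and the choice of $c_1$, we have $2sN_A\le|\partial A|$, with the boundary now counted in block bonds.

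Put $t_A=e^{2sN_A}-1$ and use the identity
$$(1+t_A)^{m_A}=1+\sum_{k\ge1}t_A(1+t_A)^{k-1}1_{m_A\ge k}.$$
Expand the product over $A$ and apply (7). This gives
$$\log\mathbb E\exp\Big(2s\sum_{b\subset U}\kappa_b\Big)\le\sum_A2sN_A\sum_{k\ge1}(ep)^{k|\partial A|}\le CpsN.$$
The last step uses the Peierls count: at most $C^j$ of the sets $A$ contain a given block and have $|\partial A|=j$.

Cauchy–Schwarz combines the two bounds. Since $sN=\lambda|U|$, the lemma follows for small $p$. ∎

**Lemma 12 (large fields).** Let $\ell$ be a power of two, let $a,\gamma>0$, and put $\lambda'=a/(2\ell)$. Suppose that
$$F^*(\lambda'1_{U'})\le\tfrac12\gamma\lambda'|U'|$$
for every union $U'$ of $\ell$-blocks with $\mathrm{th}(U')\le2\ell$. Let $P$ be any law with $\log\mathbb Ee^{h(f)}\le F^*(f)$ for all $f$. If $U$ is a union of $\ell$-blocks and $0\le\lambda\,\mathrm{th}(U)\le a/4$, then
$$\log\mathbb E\exp\Big(\lambda\ell^3\sum_{b\subset U}(|Y_b|-\gamma)_+\Big)\le2e^{-a\gamma\ell^2/4}\,|U|,$$
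where the sum is over $\ell$-blocks.

*Proof.* Order the $\ell$-blocks of $U$ so that those in any larger block are consecutive. Divide them into $m=\lceil\mathrm{th}(U)/\ell\rceil$ classes according to their index modulo $m$. Each class has thickness at most $\mathrm{th}(U)/m+\ell\le2\ell$. Since $\mathrm{th}(U)\ge\ell$, we also have $m\lambda\le\lambda'$.

By Hölder's inequality it suffices to treat one class, with $\lambda$ replaced by $\lambda'$. Put $s=\lambda'\ell^3$ and use
$$e^{s(|y|-\gamma)_+}\le1+e^{-s\gamma}(e^{sy}+e^{-sy}).$$
Expand the product over the class. By the hypothesis and the inequality $F^*(f)\le F^*(|f|)$, a term involving $j$ blocks has expectation at most $e^{-s\gamma j/2}$. So each block contributes a factor of at most $1+2e^{-s\gamma/2}$. ∎

**Proposition 13.** There is $c_0>0$ such that the following holds. If $U$ is a union of $r$-blocks, $\lambda\ge r^{-3}$ and $\lambda\,\mathrm{th}(U)\le c_0$, then
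$$F^*(\lambda1_U)\le C\lambda^2|U|.$$

*Proof.* Choose the power of two $\ell$ with $1/8<\lambda\ell^3\le1$. Then $\ell\le r$. Since $\lambda\le c_0$, we also have $\ell\ge\ell_0$ when $c_0$ is small. Apply
$$y\le\tfrac1{2\pi}\sin2\pi y+C(1-\cos2\pi y)+C(|y|-\tfrac14)_+$$
to the averages over the $\ell$-blocks of $U$. Separate the three resulting sums by Hölder's inequality.

For the first two sums use (4), with $\phi_b=1/4$ and $\phi_b=1/2$ respectively. For bounded $z$, symmetry gives
$$\nu_b[e^{z\sin2\pi Y_b}]=\nu_b[\cosh(z\sin2\pi Y_b)]\le1+C\delta_\ell ,$$
and we also have $\nu_b[e^{z(1-\cos2\pi Y_b)}]\le1+C\delta_\ell$. By Proposition 10, these two sums contribute at most $C\ell^{-6}|U|$ to $F^*$.

The third sum contributes at most $2e^{-c\ell^2}|U|$, by Lemmas 11 and 12 with $a=c_1$ and $\gamma=1/4$. Both contributions are at most $C\lambda^2|U|$. ∎

We record one consequence. Suppose a finite set $\Sigma$ satisfies $|\Sigma\cap b|\le C'\,\mathrm{side}(b)$ for all blocks $b$. Then, with constants depending also on $C'$,
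$$\mu_\Lambda\Big[\exp\Big(c\sum_{x\in\Sigma}|h_x|\Big)\Big]\le C^{|\Sigma|}.\tag{8}$$
To see this, let $U$ be the union of the $r$-blocks meeting $\Sigma$, and take $\lambda=r^{-3}$. Then $\lambda\,\mathrm{th}(U)\le\max(1,C')/r\le c_0$ for a large fixed $r$. Sum over the signs of the $h_x$, and use (2) and Proposition 13.

## 5. Stability under a tilt

From now on $L$ is a sufficiently large power of two.

**Proposition 14.** There are $c_2,C_2>0$ with the following property. Let $U$ be a union of $L$-blocks, let $0<\varepsilon\,\mathrm{th}(U)\le c_2$, and put $\gamma=(\log L)^{-1/3}$. Let $\mu_\varepsilon$ be $\mu_\Lambda$ tilted by $t=\varepsilon1_U$. For every finitely supported $f\ge C_2\gamma\varepsilon1_U$,
$$\log\mu_\varepsilon[e^{h(f)}]\le\tfrac12F^*(4f)+L^{-3}|U|.$$

*Proof.* Assume $F^*(4f)<\infty$. Choose a power of two $\ell$ within a factor $2$ of $(\log L)^{3/4}$. Sums over $b$ below run over the $\ell$-blocks of $U$. Let
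$$\varphi(y)=\Big(\frac{\sin\pi y}{\pi y}\Big)^2=\int_{-1}^1(1-|t|)\cos(2\pi ty)\,dt.$$
At integers, $\varphi(j)=1_{j=0}$ and $\varphi'(j)=0$. Thus $\mu_\varepsilon\propto\exp(-\varepsilon\sum_{x\in U}\varphi(h_x))\,\mu_\Lambda$.

*The fluctuation field.* Apply the same tilt to the fluctuation field instead of to $h$:
$$\mu'\propto\exp\Big(-\varepsilon\sum_b\sum_{x\in b}\varphi(h_x-Y_b)\Big)\mu_\Lambda .$$
By (F1), the exponent in one block has the form required by Lemma 5, with weighted mass at most $\varepsilon\ell^3e^{C\ell}$. This is below $1/2$, because $\varepsilon\le c_2/L$ and $\ell=o(\log L)$. Different blocks have disjoint edge sets. Hence $\mu'\succcurlyeq\mu_\Lambda^*$, and
$$\log\mu'[e^{h(f')}]\le F^*(f')\quad\text{for all }f'.\tag{9}$$

*The split.* Put $\psi(j,y)=\varphi(j-y)-\varphi(j)$. For integer $j$ we have $|\partial_y\psi|\le C\min(1,|y|)$. Let $\bar Y_b$ be the nearest point to $Y_b$ in $[-\gamma,\gamma]$. Then $d\mu_\varepsilon/d\mu'\propto e^{G+G'}$, where
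$$G=\varepsilon\sum_b\sum_{x\in b}\psi(h_x,\bar Y_b),\qquad|G'|\le C\varepsilon\ell^3\sum_b(|Y_b|-\gamma)_+ .$$
By Cauchy–Schwarz,
$$\mu_\varepsilon[e^{h(f)}]^2\le\mu_\varepsilon[e^G]\,\mu_\varepsilon[e^{2h(f)-G}]=\mu_\varepsilon[e^G]\,\mu_\varepsilon[e^{-G}]\;\frac{\mu'[e^{2h(f)+G'}]}{\mu'[e^{G'}]}.\tag{10}$$

*Large fields.* Since $\gamma\ell\to\infty$, Proposition 13 verifies the hypothesis of Lemma 12 with $a=c_0$. Also $\gamma\ell^2\asymp(\log L)^{7/6}$. For small $c_2$, (9) and Lemma 12 therefore give
$$\log\mu'[e^{2|G'|}]\le L^{-3}|U|.$$
Apply Cauchy–Schwarz to the numerator in (10) and Jensen's inequality to the denominator. The logarithm of the fraction is then at most $\frac12F^*(4f)+L^{-3}|U|$.

*Small fields.* Change one $h_x$, with $x\in U$, by one. Its own term in $G$ changes by at most $C\varepsilon\gamma^2$. The value $\bar Y_b$ moves by at most $\ell^{-3}$, which changes the other terms by at most $C\varepsilon\gamma$ in total. For large $C_2$, the function $G$ thus changes by at most $f_x/12$. Lemma 8 and Jensen's inequality give
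$$\log\mu_\varepsilon[e^G]+\log\mu_\varepsilon[e^{-G}]\le6\log\mu_\varepsilon[e^{h(f)/6}]\le\log\mu_\varepsilon[e^{h(f)}].$$
The last quantity is finite, so it can be absorbed into the left side of (10). ∎

## 6. Clusters of large volume

Put
$$k=\lceil(\log L)^{1/2}\rceil,\qquad R=kL.$$
Call a family $Q_1,\dots,Q_N$ of cubes of side $R$ *sparse* if their mutual distances are at least $R$ and every block of side $r$ meets at most $16(1+r/R)$ of them. Subfamilies of sparse families are sparse.

**Proposition 15.** Let $Q_1,\dots,Q_N$ be sparse. Let $U_i$ be a union of at most $27k$ $L$-blocks, contained in the $2L$-neighbourhood of $Q_i$. For $y\in U_i$, let $K_y$ be the cluster of $y$ using only open edges inside $U_i$. For all $x_i\in U_i$ and all integers $n\ge L$,
$$\mu_\Lambda(|K_{x_i}|\ge n\text{ for all }i)\le\exp\Big(-\frac{cNn}{k^{5/6}L}\Big).$$

*Proof.* Let $U=\bigcup U_i$. Let $U^+$ consist of the $L$-blocks of $U$ together with their $26$ neighbours. By monotonicity we may assume $\Lambda\supset U^+$.

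An $r$-block contains at most $\min\{r^3,\ C(1+r/R)kL^3\}$ sites of $U^+$. Hence $\mathrm{th}(U^+)\le Ck^{1/3}L$. Put
$$\varepsilon=\frac{c_3}{k^{1/3}L},\qquad n_0=\Big\lceil\frac{C_*\sqrt k}{\varepsilon}\Big\rceil,\qquad\lambda=\frac1{n_0}.$$
Here $c_3$ is small enough that $\varepsilon\,\mathrm{th}(U^+)\le\min(c_2,c_0/8)$. The constant $C_*\ge1$ is chosen in Step 3. The constants in Steps 1 and 2 do not depend on it, although the required size of $L$ does.

Let $\mu_t$ be $\mu_\Lambda$ tilted by $t1_U$, for $0\le t\le\varepsilon$.

*Step 1: most of the $U_i$ have small clusters under $\mu_\varepsilon$.* Define
$$S_i=\max_{y\in U_i}\mu_\varepsilon\big[|h_y|\,(|K_y|\wedge n_0)\big],\qquad H_i=\max_{\mathrm{dist}(y,U_i)\le1}\mu_\varepsilon[|h_y|].$$
For each of these $2N$ maxima, choose an $L$-block containing a maximizer. Let $D\subset U^+$ be the union of the chosen blocks.

Let $\mu^+$ be the model on the $L$-neighbourhood of $\Lambda$, tilted by $\varepsilon1_{U^+}$. Take
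$$f=\lambda1_{U^+}+\lambda\sqrt k\,1_D .$$
Since $\lambda/\varepsilon\asymp(\log L)^{-1/4}\gg\gamma$, Proposition 14 applies. Together with the convexity of $F^*$ and Proposition 13, it gives
$$\log\mu^+[e^{h(f)}]\le C\lambda^2kL^3N.\tag{11}$$

For a lower bound, use (3), Jensen's inequality, and $\log\cosh x\ge\frac13x\min(1,x)$ for $x\ge0$. Let $m_z$ be the sum of $f_y|h_y|$ over the sign cluster of $z$. Then
$$\log\mu^+[e^{h(f)}]\ge\tfrac13\lambda\sqrt k\sum_{z\in D}\mu^+\big[|h_z|\min(1,m_z)\big].\tag{12}$$
Let $K_z^+$ be the cluster of $z$ inside $U^+$. If $z\in D$ and $h_z\ne0$, then $\min(1,m_z)$ is at least $\lambda(|K_z^+|\wedge n_0)$, and also at least $\lambda\sqrt k$.

As a law of $(|h|,\omega)$, the measure $\mu^+$ dominates every translate of $\mu_\varepsilon$ by less than $L$. So $\mu^+[|h_z|(|K_z^+|\wedge n_0)]\ge S_i$ for every $z$ in the block chosen for $S_i$. Likewise $\mu^+[|h_z|]\ge H_i$ throughout the block chosen for $H_i$. Comparing (11) and (12), we get
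$$\sum_iS_i\le C\sqrt k\,N,\qquad\sum_iH_i\le CN.$$

By Markov's inequality, at least $N/2$ indices satisfy both $1+S_i\le\bar s:=C\sqrt k$ and $H_i\le C$. Call these indices *good*.

For good $i$ and $y\in U_i$, the six neighbours of $y$ all have bounded height with $\mu_\varepsilon$-probability at least $1/2$. Conditioning on their heights and using monotonicity in $t$ gives
$$\mu_t(h_y=0)\ge\mu_\varepsilon(h_y=0)\ge c.\tag{13}$$

*Step 2: a differential inequality.* We use a ghost field, following Hutchcroft [11]. Fix a good $i$ and put
$$s_t(n)=\max_{y\in U_i}\mu_t[|K_y|\wedge n].$$
This increases with $t$, and $s_\varepsilon(n_0)\le\bar s$.

Mark each site of $U_i$ independently with probability $1/n$, and explore the clusters in $U_i$ of all marked sites. Whenever a site is reached, query its neighbours in $U_i$ and then the edges to them. For any $x\in U_i$, this determines the indicator $g$ that $K_x$ contains a mark.

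A site is queried only if it or one of its neighbours is connected to a mark. Averaged over the marks, this has probability at most $7s_t(n)/n$.

Let $A\subset\{|K_x|\ge n\}$ be an increasing event. The average of $\mathrm{Cov}_t(1_A,g)$ over the marks is at least $\mu_t(A)(1-e^{-1}-s_t(n)/n)$. So if $s_t(n)\le n/4$, Lemma 7 and (13) give
$$\sum_{y\in U_i}\mathrm{Cov}_t(1_A,1_{h_y\ne0})\ge\frac{c_4\,n}{s_t(n)}\,\mu_t(A).\tag{14}$$
The derivative $\partial_t\mu_t(A)$ is the sum of these covariances over all $y\in U$, and each of them is nonnegative.

*Step 3: iteration.* Put
$$n_j=2^jn_0,\qquad t_0=\varepsilon,\qquad t_{j+1}=t_j-\frac{2\bar s\,(j+1)}{c_4n_j}.$$
The total decrease is $8\bar s/(c_4n_0)$. Choose $C_*$ so that this is at most $\varepsilon/2$. We claim that
$$s_{t_j}(n_j)\le\bar s\prod_{l=1}^j(1+e^{-l})\le2\bar s .$$

This holds for $j=0$. Assume it for $j$, and integrate (14) over $[t_{j+1},t_j]$. For every $y\in U_i$ we obtain
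$$\mu_{t_{j+1}}(|K_y|\ge n_j)\le e^{-(j+1)}\mu_{t_j}(|K_y|\ge n_j)\le e^{-(j+1)}\,s_{t_j}(n_j)/n_j .$$
Since $|K|\wedge2n\le|K|\wedge n+n1_{|K|\ge n}$, the claim follows for $j+1$.

Thus $s_t(n)\le2\bar s$ for all $n$, all $t\le\varepsilon/2$ and all good $i$.

Finally let $A=\bigcap_i\{|K_{x_i}|\ge n\}$, where $n\ge L\ge8\bar s$. Summing (14) over the good indices gives
$$\partial_t\log\mu_t(A)\ge\frac{c_4Nn}{4\bar s}\qquad(0\le t\le\varepsilon/2).$$
Integrate in $t$ and use $\varepsilon/\bar s\ge c/(k^{5/6}L)$. ∎

## 7. Clusters of small volume, and proof of Theorem 3

Put $M=(\log L)^{0.95}$. Let $C_y$ be the cluster of $y$ using only open edges in the box $\{z:|z-y|\le L\}$. Call $y$ *slim* if $C_y$ reaches distance $L$ from $y$ and $|C_y|\le ML$.

**Lemma 16.** If $Q_1,\dots,Q_N$ is sparse and $y_i\in Q_i$, then
$$\mu_\Lambda(\text{all }y_i\text{ are slim})\le e^{-N\sqrt L}.$$

*Proof.* Put $H=(\log L)^{0.02}$. Around a slim site $y$, consider the spheres $\mathcal S_j=\{z:|z-y|=j\}$ for $0\le j\le L$. Let $\bar C_y$ be $C_y$ together with its neighbours. This is a connected set of at most $7ML$ sites.

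Call $y$ *high* if at least $L/4$ of the spheres contain a site of $\bar C_y$ with $|h|>H$. Otherwise call it *low*. We bound the probability that $N'$ specified sites $y_i$ are all slim and of the same type.

*High sites.* For each of them choose $L/4$ sites of $\bar C_y$ with $|h|>H$, on distinct spheres. List these in depth-first order along a spanning tree of $\bar C_y$ rooted at $y$. The successive displacements have total $\ell^1$ length at most $14ML$. With $d=3L/4$, the number of possible lists is at most
$$2^d\binom{\lceil14ML\rceil+d}{d}\le(CM)^d .$$

Let $\Sigma$ be the union of the $N'$ lists. An $r$-block meets at most $C(1+r/R)$ lists, each in at most $\min(r,L)$ sites. So (8) applies to $\Sigma$. The total probability is at most
$$(CM^3e^{-cH})^{LN'/4}\le e^{-LN'}.$$

*Low sites.* Condition on $h$. The edges are then independent, and the $N'$ boxes are disjoint.

In one box, let $C^j$ be the cluster of $y$ in the box of radius $j$. Let $\Gamma_j$ be the set of edges from $C^j$ to $\mathcal S_{j+1}$. Call an index $j<L$ *weak* if $|\Gamma_j|\le12M$ and all endpoints of edges of $\Gamma_j$ have $|h|\le H$. This is determined before the edges of $\Gamma_j$ are examined.

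At a weak index, all edges of $\Gamma_j$ are closed with conditional probability at least $e^{-CMH^2}\ge L^{-1/4}$. If that happens, $C_y$ does not reach distance $L$.

For a low slim site, at most $L/4$ spheres contain more than $4M$ sites of $C_y$. The height condition fails for at most $L/2$ indices. So the cluster survives at least $L/4$ weak indices. The probability of this in all $N'$ boxes is at most $e^{-N'L^{3/4}/4}$.

Among $N$ slim sites, at least $N/2$ have the same type. The total probability is therefore at most $2^Ne^{-NL^{3/4}/8}\le e^{-N\sqrt L}$. ∎

*Proof of Theorem 3.* Call a cube *crossed* if an open path inside it joins two opposite faces. We use a binary-tree decomposition, as in [20].

*The tree.* A crossed cube of side $2r$ contains two disjoint crossed cubes of side $r$. To see this, cut it in half across the crossing direction and take a subpath crossing each half. Stop each subpath when its bounding box first has a side of $r$ sites. Then enlarge that bounding box to a cube inside the same half.

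Starting from a fixed crossed cube of side $2^jR$, iterate this down to $2^j$ disjoint crossed cubes of side $R$, the *leaves*. The number of possible trees is at most
$$\prod_{l=1}^j(2^lR)^{6\cdot2^{j-l}}\le R^{C2^j}.$$

A block of side $r$ meets at most eight disjoint cubes of a common side $r'\ge r$. Using the generation with the smallest such side, or the root if there is none, we see that it meets at most $16(1+r/R)$ leaves. A greedy choice, determined by the tree, thus gives a sparse family of $N\ge2^j/125$ leaves $Q_i$.

*One leaf.* A crossing path in $Q_i$, starting at $x_i$, visits at least $k$ $L$-blocks. Let $U_i$ consist of the first $k$ blocks visited, together with their $26$ neighbours. The visited blocks form a connected set, so there are at most $R^3C^k$ possibilities for $(x_i,U_i)$.

At least $k/27$ of these $k$ blocks have indices in one residue class modulo $3$. In each of them, take the first site $y$ of the path. The boxes of radius $L$ around these sites are disjoint and lie in $U_i$. Each $C_y$ reaches distance $L$ and is contained in $K_{x_i}$. Hence either $Q_i$ contains a slim site, or $|K_{x_i}|\ge kML/27$.

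*The union bound.* One of these two alternatives holds in at least $N/2$ of the cubes $Q_i$. By Lemma 16 and Proposition 15, a given tree has probability at most
$$2^N\Big[\big(R^3e^{-\sqrt L}\big)^{N/2}+\big(R^3C^ke^{-ck^{1/6}M}\big)^{N/2}\Big].$$
We have $k^{1/6}M\ge(\log L)^{1.03}$, while $k+\log R=O(\log L)$. So we can fix $L$, depending only on $w$, such that the sum over trees is at most $e^{-2^j}$ for every $j$ and $\Lambda$.

If the cluster of $x$ reaches distance $n\ge2^jR$, then one of at most $n^3$ cubes of side $2^jR$ containing $x$ is crossed. Taking $j$ maximal proves the first bound of the theorem.

For the second, note that $\mu_\Lambda[h_xh_y]=\mu_\Lambda[|h_x||h_y|1_{x\leftrightarrow y}]$. Apply Hölder's inequality and (8) for single sites. ∎

## 8. The gauge theory

We have $e^{\beta\cos\theta}=\sum_jI_j(\beta)e^{ij\theta}$, where $I_j$ is the modified Bessel function.

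**Lemma 17.** The weight $w(j)=e^{-\beta}I_j(\beta)$ is admissible for every $\beta>0$.

*Proof.* Condition (W2) is clear. Let a dot denote $\beta\,d/d\beta$, and put $y_j=\dot I_j/I_j$ for $j\ge0$. The power series of $I_j$ has nonnegative coefficients, so $\dot y_j$ is a variance and is nonnegative.

Bessel's equation gives $\dot y_j=\beta^2+j^2-y_j^2$. Since $I_{j\pm1}=I_j'\mp jI_j/\beta$,
$$e^{-V''(j)}=\frac{I_{j-1}I_{j+1}}{I_j^2}=\frac{y_j^2-j^2}{\beta^2}=1-\frac{\dot y_j}{\beta^2}.$$
So $V''\ge0$, and it remains to show that $\dot y_{j+1}\le\dot y_j$.

Put $z=y_{j+1}-y_j$ and $P=I_jI_{j+1}$. Then $\dot z=2j+1-(y_j+y_{j+1})z$, and therefore
$$(Pz)^{\cdot}=(2j+1)P,\qquad(P\dot z)^{\cdot}=-Pz\,(\dot y_j+\dot y_{j+1}).$$
Both $Pz$ and $P\dot z$ tend to $0$ as $\beta\to0$. The first identity gives $z>0$, and the second then gives $\dot z\le0$. ∎

*Proof of Theorem 1.* Let $\Lambda$ be the set of unit cubes of $\Delta$, viewed as sites of the dual lattice. Expand every plaquette weight in its Fourier series and integrate over the angles. Each closed integer 2-chain in $\Delta$ is the boundary of a unique integer 3-chain $h$. Hence
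$$\langle W_s\rangle=\mu_\Lambda[O_s],\qquad O_s=\prod_p\frac{w(\mathbf n_p-s_p)}{w(\mathbf n_p)},$$
where $\mathbf n_p$ is the gradient of $h$ across $p$. For disjoint supports, $O_{s+s'}=O_sO_{s'}$. So we must bound $\mathrm{Cov}(O_s,O_{s'})$.

The recurrence $I_{j-1}=I_{j+1}+2jI_j/\beta$ shows that $O_s$ is bounded by a polynomial in the $|\mathbf n_p|$. By (8), its fourth moment is bounded in terms of $\beta$ and $\|s\|_1$. Replacing both observables by their minima with a level $T\ge1$ therefore changes the covariance by at most $C/T$.

Let $X$ be $T$ times the sum of the heights on which $O_s$ depends, and define $X'$ likewise for $O_{s'}$. The functions $X\pm(O_s\wedge T)$ and $X'\pm(O_{s'}\wedge T)$ are increasing. As in Newman [16], FKG gives
$$|\mathrm{Cov}(O_s\wedge T,\,O_{s'}\wedge T)|\le\mathrm{Cov}(X,X')\le CT^2e^{-cd}.$$
Here $d$ is the distance between the supports, and the last step is Theorem 3. Taking $T=e^{cd/3}$ proves the bound with $m=c/3$.

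The constants in §§2–7 depend on $w$ only through $\alpha$, $C_1$ and the constants in $w(j)\ge ce^{-Cj^2}$. All of these can be chosen uniformly for $\beta$ in a compact subset of $(0,\infty)$. ∎

*Proof of Corollary 2.* (a) By Ginibre's inequality [6], each $\langle W_s\rangle$ increases with $\Delta$. So the infinite-volume limit exists and is translation invariant. It is reflection positive, and its transfer operator $\mathsf T$ is a positive self-adjoint contraction [18].

Centred linear combinations of the $W_s$ supported in a half-space give a dense set of vectors $\psi$ in the orthogonal complement of the vacuum. For each of them, Theorem 1 gives $(\psi,\mathsf T^n\psi)\le C_\psi e^{-mn}$. So the spectral measure of each such $\psi$ is supported in $[0,e^{-m}]$, and (a) follows by density.

(b) The $j$-th derivative of $\log Z_{\Delta,\beta}$ is the sum, over $p_1,\dots,p_j$, of the joint cumulants of $\cos\theta_{p_1},\dots,\cos\theta_{p_j}$. If these plaquettes have diameter $d$, they split into two groups at distance at least $d/j$.

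The cumulant is a polynomial in joint moments, and it vanishes if all these moments factorize between the two groups. By Theorem 1 it is therefore at most $C_je^{-md/j}$ in absolute value.

So every derivative of $|\Delta|^{-1}\log Z_{\Delta,\beta}$ is bounded uniformly in $\Delta$ and locally uniformly in $\beta$. By the Arzelà–Ascoli theorem, the limiting free energy is $C^\infty$. ∎
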